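\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\arabic*.}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Obar}{\overline{\mathcal{O}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Cone}{\operatorname{Cone}}
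\newcommand{\coker}{\operatorname{coker}}
\newcommand{\et}{{\operatorname{\acute{e}t}}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}
\title{The Primitive Comparison Theorem without almost mathematics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G22, 14F30, 14G45}

\begin{abstract}
We show that the primitive comparison map of a proper rigid space is an isomorphism, and not only an almost isomorphism. This holds in characteristic $0$, in characteristic $p$, and in families. For an arbitrary overconvergent $\F_p$-sheaf, we prove that the comparison holds if and only if \'etale cohomology is invariant under extension of the base field. In characteristic $0$ it holds for all Zariski-constructible sheaves. In characteristic $p$ we construct a Zariski-constructible sheaf on $\PP^1$ for which it fails, even in the almost sense.
\end{abstract}
\maketitle

\section{Introduction}
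Let $K$ be a complete algebraically closed non-archimedean field of residue characteristic $p$, let $K^+\subseteq K$ be an open and bounded valuation subring, and let $\varpi$ be a pseudo-uniformiser dividing $p$ in $K^+$. For a proper rigid space $X$ over $(K,K^+)$ and an \'etale sheaf $F$ of $\F_p$-vector spaces, there is a natural map
\begin{equation}\label{eq:pc}
H^n_\et(X,F)\otimes_{\F_p}K^+/\varpi\to H^n_\et(X,F\otimes_{\F_p}\O^+/\varpi).
\end{equation}
Scholze's Primitive Comparison Theorem \cite[Theorem~5.1]{Sch13a}\cite[Theorem~3.17]{Sch13b}, which has its origin in work of Faltings \cite{Fal02}, says that this is an almost isomorphism when $K$ has characteristic $0$ and $F$ is a local system. In characteristic $0$ the same is known for Zariski-constructible $F$, see \cite[Lemma~6.3.7]{Zav21} and \cite[\S3]{BH22}. Heuer \cite{Heu24} proved the theorem for local systems in characteristic $p$.

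These results leave two questions. The first is whether almost mathematics is needed at all. Bhatt records this as open in his discussion of \cite[Theorem~4.15]{Bha18}, and the later extensions that we know of \cite{Man22,Heu24,ALM24,PY25,LNRZ26} are all almost statements. The second is for which sheaves the comparison holds, and in particular whether Heuer's theorem extends to Zariski-constructible sheaves. This article answers both.

\subsection{The integral Primitive Comparison Theorem}
We call a Zariski-constructible sheaf \emph{quasi-unipotent} if on each stratum it becomes unipotent after a finite cover of the closure of the stratum (Definition~\ref{d:qu}). Local systems are quasi-unipotent, and so are analytifications of constructible sheaves. In characteristic $0$, every Zariski-constructible sheaf is quasi-unipotent.

\begin{Theorem}\label{t:main}
Let $X$ be a proper rigid space over $(K,K^+)$, of either characteristic, and let $F$ be a quasi-unipotent Zariski-constructible $\F_p$-sheaf. Then for all $n\geq 0$, the map \eqref{eq:pc} is an isomorphism of finite free $K^+/\varpi$-modules.
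\end{Theorem}

For local systems in characteristic $p$, this removes the word ``almost'' from \cite[Theorem~1.1]{Heu24}. It has the same effect on \cite[Theorem~1.2]{Heu24} and on the comparison for $A_{\inf}$ in \cite[Theorem~5.7]{BMS18}:

\begin{Corollary}\label{c:integral}
Let $X$ be a proper rigid space over $(K,K^+)$.
\begin{enumerate}
\item If $K$ has characteristic $p$, then for any $\F_p$-local system $\LL$,
\[H^n_\et(X,\LL)\otimes_{\F_p}K^+= H^n_\et(X^\perf,\LL\otimes_{\F_p}\O^+).\]
\item If $K$ has characteristic $0$, then for any $\Z_p$-local system $\LL$ of finite rank,
\begin{align*}
R\Gamma_v(X,\LL)\otimes^L_{\Z_p}K^+&=R\Gamma_v(X,\LL\otimes_{\Z_p}\O^+),\\
R\Gamma_v(X,\LL)\otimes^L_{\Z_p}W(K^{\flat+})&=R\Gamma_v(X,\LL\otimes_{\Z_p}W(\O^{\flat+})).
\end{align*}
\end{enumerate}
\end{Corollary}

The proof takes the almost comparison as an input. The new ingredient is a second comparison theorem, for the sheaf $\O^+/\m\O^+$ where $\m$ is the maximal ideal of $\O_K$. This sheaf is almost zero, and its cohomology is exactly what almost mathematics discards.

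\subsection{A criterion for general coefficients}
Let $\Omega$ be the completed algebraic closure of $K(T)$ with respect to the Gauss norm. The next result characterises the overconvergent sheaves that satisfy the comparison, in terms of their \'etale cohomology alone.

\begin{Theorem}\label{t:criterion}
Let $X$ be a proper rigid space over $(K,\O_K)$, and let $F$ be any overconvergent $\F_p$-sheaf. The following are equivalent:
\begin{enumerate}
\item The map \eqref{eq:pc} is an isomorphism for all $n$.
\item The map \eqref{eq:pc} is an almost isomorphism for all $n$.
\item The map $H^n_\et(X,F)\to H^n_\et(X_L,F)$ is an isomorphism for all $n$ and all complete algebraically closed extensions $L$ of $K$.
\item The map $H^n_\et(X,F)\to H^n_\et(X_\Omega,F)$ has finite cokernel for all $n$.
\end{enumerate}
In particular, they hold whenever all groups $H^n_\et(X_\Omega,F)$ are finite.
\end{Theorem}

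Finiteness and base change are usually obtained as consequences of the Primitive Comparison Theorem \cite{Sch13a,BH22,Heu24}. Theorem~\ref{t:criterion} provides a converse to both implications.

\subsection{A counterexample in characteristic $p$}
The natural hope is that Theorem~\ref{t:main} holds for all Zariski-constructible sheaves in characteristic $p$, as it does in characteristic $0$. This is false.

\begin{Theorem}\label{t:counter}
Assume that $K$ has characteristic $p$ and $K^+=\O_K$. Let $j:\A^1\to\PP^1$ be the inclusion of rigid spaces. There is an $\F_p$-local system $\LL$ on $\A^1$, of rank $2$ if $p\geq5$ and of rank $4$ otherwise, such that for $F=j_!\LL$:
\begin{enumerate}
\item The group $H^2_\et(\PP^1_\Omega,F)$ is infinite, and $H^2_\et(\PP^1,F)$ does not surject onto it.
\item The map \eqref{eq:pc} is not an almost isomorphism for some $n$.
\end{enumerate}
\end{Theorem}

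Thus the Proper Base Change Theorem of Bhatt--Hansen \cite[Theorem~3.15]{BH22} does not extend to characteristic $p$. Neither does the vanishing of $H^n_\et(X,\LL)$ for $n>\dim X$ in \cite[Corollary~3.4]{Heu24} extend from local systems to Zariski-constructible sheaves.

\subsection{Families over $\Z_p$}
Finally, we obtain the integral form of \cite[Theorem~1.3]{Heu24}.

\begin{Theorem}\label{t:relative}
Let $f:X\to S$ be a proper morphism of finite type of analytic adic spaces over $\Z_p$. Let $\varpi\in\O(S)$ be a topologically nilpotent unit with $p\in\varpi\O^+(S)$. Then
\[(R^nf_{\tau\ast}F)\otimes_{\F_p}\O^+_S/\varpi\to R^nf_{\tau\ast}(F\otimes_{\F_p}\O^+_X/\varpi)\]
is an isomorphism for all $n$ in each of the following cases:
\begin{enumerate}
\item $\tau=v$ and $F$ is an $\F_p$-local system;
\item $\tau=\et$, the space $S$ is locally Noetherian, and $F$ is quasi-unipotent Zariski-constructible on each geometric fibre of $f$.
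\end{enumerate}
\end{Theorem}

\section{Setup and recollections}
\subsection{Notation}
We keep $(K,K^+)$, $\varpi$ and $\m$ as in the introduction, and put $k=\O_K/\m$ and $k^+=K^+/\m$. The ideal $\m$ is the increasing union of the free modules $\varpi^{1/n}K^+$. A $K^+$-module $N$ is almost zero if $\m N=0$, or equivalently $\m\otimes_{K^+}N=0$.

Rigid spaces are adic spaces locally of finite type over $\Spa(K,K^+)$, and properness is meant in the sense of \cite[\S1.3]{Hub96}. For a rigid space $X$, we write $X^\circ$ for its base change to $\Spa(K,\O_K)$. Unless we say otherwise, sheaves are \'etale sheaves of $\F_p$-vector spaces, cohomology is \'etale cohomology, and $\otimes$ is taken over $\F_p$. Local systems have finite rank. The $p$-power Frobenius is denoted by $\phi$.

\subsection{Diamonds}\label{s:diamonds}
We identify an analytic adic space with its diamond, which has the same \'etale site \cite[Lemma~15.6]{Sch22}. \'Etale cohomology satisfies descent along quasi-pro-\'etale covers \cite[Proposition~14.8]{Sch22}. On spatial diamonds, it commutes with filtered colimits of sheaves and turns cofiltered limits of spaces into colimits \cite[Proposition~14.9]{Sch22}.

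A quasi-compact separated rigid space $X$ has a quasi-pro-\'etale cover $Y\to X$ by a strictly totally disconnected perfectoid space. All terms $Y_i$ of its \v{C}ech nerve are again strictly totally disconnected \cite[Proposition~11.24, Lemma~7.19]{Sch22}. Such spaces have no higher \'etale cohomology. Their connected components are of the form $\Spa(C,C^+)$, with $C$ algebraically closed and $C^+$ a valuation ring.

A geometric point of $X$ is a quasi-pro-\'etale map from such a space $\Spa(C,C^+)$. The stalk of $\O^+/\varpi$ at this point is $C^+/\varpi$. Comparing stalks, we find
\begin{equation}\label{eq:pullback}
g^{-1}(\O^+/\varpi)=\O^+/\varpi
\end{equation}
for any finite or quasi-pro-\'etale morphism $g$ between rigid or perfectoid spaces.

\subsection{Coefficients}
A sheaf is \emph{overconvergent} if its pullback along every geometric point $\Spa(C,C^+)\to X$ is constant. This property is stable under pullback.

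\begin{Lemma}\label{l:rank-one}
If $F$ is an overconvergent sheaf on a rigid space $X$, then $H^n(X,F)=H^n(X^\circ,F)$.
\end{Lemma}
\begin{proof}
This is well known, cf.\ \cite[Proposition~8.2.3]{Hub96}. The fibre of $\iota:X^\circ\to X$ over a geometric point $\Spa(C,C^+)$ is $\Spa(C,C'^+)$ for a valuation ring $C'^+\supseteq C^+$. Hence $F\to R\iota_\ast\iota^{-1}F$ is an isomorphism on stalks.
\end{proof}

\begin{Definition}\label{d:qu}
Let $X$ be a quasi-compact rigid space. A sheaf $F$ is \emph{Zariski-constructible} if there is a chain of Zariski-closed subspaces $X=X_0\supseteq\dots\supseteq X_r=\emptyset$ such that $F$ is a local system on each $U_i=X_i\setminus X_{i+1}$.

When $K^+=\O_K$, we call $F$ \emph{quasi-unipotent} if the chain can be chosen so that for each $i$ there is a finite morphism $g_i:Z_i\to X_i$, with image containing $U_i$, for which the pullback of $F$ to $g_i^{-1}(U_i)$ is a successive extension of copies of $\F_p$. For general $K^+$, we ask this of $F|_{X^\circ}$.
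\end{Definition}

Zariski-constructible sheaves are overconvergent, since a geometric point maps into a single stratum. To check quasi-unipotence, one may refine the chain so that the strata are connected and normal. It then suffices that the finite \'etale cover trivialising $F|_{U_i}$ extends to a finite cover of the closure of $U_i$. This is clear for local systems on $X$ and for analytifications of constructible sheaves. In characteristic $0$ it always holds, by \cite[Theorem~1.6]{Han20} applied to the normalisation of the closure. In characteristic $p$, the class also contains sheaves with $p$-group monodromy on the strata, such as those coming from Artin--Schreier equations with essential singularities.

\subsection{The almost comparison}
We use the following case of the known results.

\begin{Theorem}[Scholze, Heuer]\label{t:almost}
Let $X$ be a proper rigid space over $(K,\O_K)$ and let $\LL$ be an $\F_p$-local system. Then $\bigoplus_nH^n(X,\LL)$ is finite, and \eqref{eq:pc} is an almost isomorphism for $F=\LL$.
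\end{Theorem}

See \cite{Sch13a,Sch13b} for characteristic $0$, and \cite[Theorem~3.2, Corollary~3.4, Theorem~4.1]{Heu24} for characteristic $p$ and for general $\varpi$.

\section{The integral Primitive Comparison Theorem}
Put $\Obar:=\O^+/\m\O^+$. This section is devoted to the following result, which requires no finiteness assumption on the coefficients.

\begin{Theorem}\label{t:residual}
Let $X$ be a proper rigid space over $(K,K^+)$ and let $F$ be an overconvergent sheaf. Then for all $n$, the natural map
\[H^n(X,F)\otimes k^+\to H^n(X,F\otimes\Obar)\]
is an isomorphism.
\end{Theorem}

We first explain how this removes almost mathematics.

\begin{Corollary}\label{c:upgrade}
For $X$ and $F$ as in Theorem~\ref{t:residual}, the following are equivalent:
\begin{enumerate}
\item The map \eqref{eq:pc} is an isomorphism for all $n$.
\item The map \eqref{eq:pc} is an almost isomorphism for all $n$.
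\item The map \eqref{eq:pc} for $X^\circ$ is an almost isomorphism for all $n$.
\end{enumerate}
\end{Corollary}
\begin{proof}
For a $K^+/\varpi$-module $N$, put $\widetilde N=N\otimes_{K^+}\O^+$ and consider
\[c_N:H^\ast(X,F)\otimes N\to H^\ast(X,F\otimes\widetilde N).\]
The sheaf $\O^+$ is torsion-free, hence flat over $K^+$. So a short exact sequence of modules induces compatible long exact sequences on both sides. Put $N_1=K^+/\varpi$ and $N_2=\m/\varpi\m=\m\otimes_{K^+}N_1$. There is an exact sequence
\[0\to k^+\xrightarrow{\varpi}N_2\to N_1\to k^+\to0,\]
and $c_{k^+}$ is bijective by Theorem~\ref{t:residual}. By the 5-Lemma, $c_{N_1}$ is bijective if and only if $c_{N_2}$ is. Since $\m$ is a filtered union of free modules, we have $c_{N_2}=\m\otimes_{K^+}c_{N_1}$. Thus $c_{N_2}$ is bijective if and only if $c_{N_1}$ is an almost isomorphism. This shows that 1 and 2 are equivalent.

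The stalk of $\widetilde N_2$ at $\Spa(C,C^+)$ is $\m_C/\varpi\m_C$, which does not depend on $C^+$. So $\widetilde N_2$ is overconvergent, and by Lemma~\ref{l:rank-one} the maps $c_{N_2}$ for $X$ and for $X^\circ$ agree. Hence 2 and 3 are equivalent.
\end{proof}

\subsection{Riemann--Zariski spaces}
The local input is a form of the fact that in characteristic $p$, the higher cohomology of the structure sheaf of a proper scheme is killed by finite covers. This is due to Hochster--Huneke \cite{HH92} and Bhatt \cite{Bha12}. We include their argument, which is very short in the form that we need.

\begin{Lemma}\label{l:RZ}
Let $\kappa$ be an algebraically closed field of characteristic $p$ and let $A\subseteq\kappa$ be a subring. Let $Z$ be the Riemann--Zariski space of valuation rings of $\kappa$ containing $A$, with its structure sheaf $\O_Z(U)=\bigcap_{V\in U}V$. Then $H^0(Z,\O_Z)$ is the integral closure of $A$ in $\kappa$, and $H^n(Z,\O_Z)=0$ for $n>0$.
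\end{Lemma}
\begin{proof}
The statement about $H^0$ is classical. Let $n>0$ and $c\in H^n(Z,\O_Z)$. As a locally ringed space, $Z$ is the cofiltered limit of the schemes $Z_0$ obtained by taking a finitely generated subring $A_0\subseteq A$ and the closure in $\PP^r_{A_0}$ of a point of $\PP^r(\kappa)$. So $c$ comes from some $H^n(Z_0,\O_{Z_0})$. This is a finite module over the Noetherian ring $A_0$. It follows that $Q(c)=0$ for an operator
\[Q=\phi^d+a_1\phi^{d-1}+\dots+a_d,\qquad a_i\in A_0.\]
Now $Q$ is given by a monic polynomial, and the stalks of $\O_Z$ are integrally closed in the algebraically closed field $\kappa$. Hence $Q:\O_Z\to\O_Z$ is surjective, and its kernel is the constant sheaf on the roots of this polynomial in $\kappa$. Since $Z$ is irreducible, constant sheaves on $Z$ are flasque. Therefore $Q$ is injective on $H^n(Z,\O_Z)$, and $c=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:residual}}
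We reduce to Lemma~\ref{l:RZ} by means of canonical compactifications. Scholze makes a similar reduction in his proof of proper base change in \cite[\S19]{Sch22}.

Let $G$ be the cone of $F\otimes k^+\to F\otimes\Obar$, where $k^+$ is regarded as a constant sheaf. Since cohomology commutes with direct sums, we must show that $R\Gamma(X,G)=0$.

For an affinoid perfectoid space $Y=\Spa(R,R^+)$ over $(K,K^+)$, put
\[\overline Y=\Spa(R,R^{\min}),\]
where $R^{\min}$ is the integral closure of $K^++R^{\circ\circ}$ in $R$. This is the canonical compactification of $Y$ over $(K,K^+)$. Let $Y\to X$ be a strictly totally disconnected quasi-pro-\'etale cover with \v{C}ech nerve $Y_\bullet$. Because $X$ is proper, $Y\to X$ extends uniquely to a map $\overline Y\to X$, which is the canonical compactification of $Y\to X$. Canonical compactifications commute with fibre products and preserve quasi-pro-\'etale maps; see \cite[Propositions~18.6, 18.7, Corollary~18.8]{Sch22} for these facts. Hence $\overline Y\to X$ is a quasi-pro-\'etale cover with \v{C}ech nerve $\overline{Y_\bullet}$. By descent, it suffices to show that $R\Gamma(\overline{Y_i},G)=0$ for all $i$.

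The spaces $Y_i$ and $\overline{Y_i}$ have the same ring of functions, and thus the same profinite set $\Pi$ of connected components. The stalks of the derived pushforward of $G$ to $\Pi$ are the cohomology complexes of the components of $\overline{Y_i}$, since each component is the limit of its open and closed neighbourhoods. These components have the form $Z=\Spa(C,C^{\min})$ with $C$ algebraically closed. We are thus reduced to showing that $R\Gamma(Z,G)=0$.

Let $\kappa$ be the residue field of $\O_C$. Reduction modulo $\m_C$ identifies $|Z|$ with the Riemann--Zariski space of $k^+\subseteq\kappa$. Every \'etale map to $Z$ is a local isomorphism, as $C$ is algebraically closed, so \'etale cohomology on $Z$ is sheaf cohomology on $|Z|$. By \eqref{eq:pullback}, the pullback of $\Obar$ to $Z$ is the structure sheaf of the Riemann--Zariski space. As $F$ is overconvergent, the map from $F|_Z$ to the constant sheaf on its generic stalk $F_\eta$ is an isomorphism. Therefore
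\[R\Gamma(Z,F\otimes k^+)=F_\eta\otimes k^+,\qquad R\Gamma(Z,F\otimes\Obar)=F_\eta\otimes R\Gamma(Z,\Obar).\]
Finally, $k$ is algebraically closed and $k^+$ is a valuation ring of $k$, so $k^+$ is integrally closed in $\kappa$. Lemma~\ref{l:RZ} gives $R\Gamma(Z,\Obar)=k^+$. \qed

\subsection{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:integral}}
It remains to carry out a d\'evissage of the kind used in \cite[\S3]{Sch13b} and \cite[\S3]{BH22}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Corollary~\ref{c:upgrade} and Lemma~\ref{l:rank-one}, we may assume that $K^+=\O_K$. Call a sheaf on a proper rigid space \emph{good} if its cohomology groups are finite and \eqref{eq:pc} is an isomorphism in all degrees. We have the following four properties.
\begin{enumerate}[(a)]
\item The sheaf $\F_p$ is good, by Theorem~\ref{t:almost} and Corollary~\ref{c:upgrade}.
\item If two terms of a short exact sequence are good, then so is the third.
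\item A sheaf with a right resolution by good sheaves is good, by the spectral sequence of the resolution.
\item If $g$ is finite and $G$ is good, then so is $g_\ast G$. Indeed, $g_\ast$ is exact and its stalks are the direct sums of the stalks in the fibre \cite[\S2.6]{Hub96}. With \eqref{eq:pullback}, this gives $g_\ast G\otimes\O^+/\varpi=g_\ast(G\otimes\O^+/\varpi)$.
\end{enumerate}
If $j$ is a Zariski-open immersion into a proper rigid space, with closed complement $i$, then the sequence $0\to j_!\F_p\to\F_p\to i_\ast\F_p\to0$ shows that $j_!\F_p$ is good. Hence so is the extension by zero along $j$ of any successive extension of copies of $\F_p$.

By (b) and (d), it suffices to show for each $i$ that the extension by zero $G$ of $F|_{U_i}$ to $X_i$ is good. Let $h_m$ be the projection to $X_i$ from the $(m+1)$-fold fibre product of $g_i:Z_i\to X_i$. Each $h_m^{-1}G$ is good by the previous paragraph. The complex $h_{\bullet\ast}h_\bullet^{-1}G$ is a resolution of $G$, as one sees on stalks. We conclude by (c) and (d).
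\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:integral}]
For part 1, consider the cone of
\[R\Gamma(X,\LL)\otimes K^+\to R\Gamma(X^\perf,\LL\otimes\O^+).\]
Its cohomology is almost zero by \cite[Theorem~3.2]{Heu24}. By Theorem~\ref{t:main} and \eqref{eq:pullback}, multiplication by $\varpi$ on this cohomology is bijective. So it vanishes.

For part 2, the sheaves $\LL$ and $\LL\otimes_{\Z_p}\O^+$ are derived $p$-complete, and $\LL\otimes_{\Z_p}W(\O^{\flat+})$ is derived $(p,[p^\flat])$-complete. This is because $X_v$ is replete and their sections on affinoid perfectoid spaces trivialising $\LL$ are complete. The cohomology of $\LL/p$ is finite, so $R\Gamma_v(X,\LL)$ is a perfect complex. Hence both sides of both comparison maps are complete. Modulo $p$, respectively modulo $(p,[p^\flat])$, each map becomes \eqref{eq:pc} for $F=\LL/p$ and $\varpi=p$. Here we use that \'etale and v-cohomology agree for $\LL/p$ and for $\LL/p\otimes\O^+/p$, see \cite[\S2.4]{Heu24}. We conclude by Theorem~\ref{t:main} and derived Nakayama.
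\end{proof}

\begin{Remark}
The same argument proves part 2 on the pro-\'etale site of \cite{Sch13a}, provided that the completed sheaves are defined by derived completion.
\end{Remark}

\section{Primitive Comparison and base change}
In this section we prove Theorem~\ref{t:criterion}. Throughout, $X$ is proper over $(K,\O_K)$ and $F$ is overconvergent. We measure the failure of \eqref{eq:pc} by a sequence of Frobenius modules $W^n$. We then show that the first non-zero $W^n$ embeds into the cokernel of base change to $\Omega$ in degree $n+1$.

\begin{Remark}
We compare the theorem with earlier work.
\begin{enumerate}
\item The implication from 2 to 3 is the argument of Bhatt--Hansen \cite[Theorem~3.15]{BH22}, which is also used in \cite[\S5]{Heu24}. Recovering \'etale cohomology from a Frobenius module is the idea of \cite[\S5]{Sch13a} and of Mann's Riemann--Hilbert correspondence \cite[\S3.9]{Man22}.
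\item Some condition on $F$ is needed. The comparison fails for the compactly supported cohomology of the open disc, see \cite{PY25}. Further negative examples can be found in \cite[\S5.2]{ALM24}.
\item If $j:U\to X$ is a partially proper open immersion, then $j_!$ preserves overconvergent sheaves. So the theorem applies to compactly supported cohomology. For example, Pignon-Ywanne's almost comparison for $p$-adic period domains \cite{PY25} is an actual isomorphism.
\end{enumerate}
\end{Remark}

\subsection{The defect of the comparison}
Let $K^\flat$ be the tilt of $K$, which is $K$ itself in characteristic $p$. Put $\Lambda=\O_{K^\flat}$, and choose $t\in\Lambda$ with $|t^\sharp|=|\varpi|$. Let $Y_\bullet$ be the \v{C}ech nerve of a strictly totally disconnected cover of $X$. We replace each $Y_i$ by its tilt, so that $\O^+_{Y_i}/t$ is the pullback of $\O^+_X/\varpi$. Define complexes
\[V^\bullet=\Gamma(Y_\bullet,F),\qquad A^\bullet=\Gamma(Y_\bullet,F\otimes\O^+),\qquad D=\Cone(V^\bullet\otimes\Lambda\to A^\bullet).\]
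The terms of $D$ are flat $\Lambda$-modules, and $D$ carries a bijective semilinear Frobenius $\phi$. For any complete perfect extension $M$ of $K^\flat$, put
\[E_M=D\otimes_\Lambda M/\m_M,\qquad \cC_M=\Cone(\phi-1:E_M\to E_M)[-1],\qquad W^n=H^n(E_{K^\flat}).\]
The modules $W^n$ are $t$-power torsion and have a bijective Frobenius. By flatness we have $H^n(E_M)=W^n\otimes_\Lambda\O_M$. This gives short exact sequences
\begin{equation}\label{eq:ses}
0\to\coker(\phi-1\mid W^{n-1}\otimes_\Lambda\O_M)\to H^n(\cC_M)\to\ker(\phi-1\mid W^n\otimes_\Lambda\O_M)\to0.
\end{equation}

\begin{Lemma}\label{l:defect}
The map \eqref{eq:pc} is an isomorphism for all $n$ if and only if $W^n=0$ for all $n$.
\end{Lemma}
\begin{proof}
The functor $\Gamma(Y_i,-)$ is exact and commutes with direct sums. So by descent, $D/t$ is a cone of the comparison map for $\O^+/\varpi$, and $D\otimes_\Lambda k$ is a cone of the comparison map for $\Obar$. The latter is acyclic by Theorem~\ref{t:residual}. Hence $W^n=H^n(D\otimes_\Lambda K^\flat/\Lambda)$. The sequence
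\[0\to\Lambda/t\to K^\flat/\Lambda\xrightarrow{t}K^\flat/\Lambda\to0\]
now shows that $D/t$ is acyclic if and only if $t$ acts bijectively on all $W^n$. As these modules are $t$-power torsion, this means that they vanish.
\end{proof}

\begin{Lemma}\label{l:cone}
\begin{enumerate}
\item For any complete algebraically closed extension $L$ of $K$, the complex $\cC_{L^\flat}$ is a cone of $R\Gamma(X,F)\to R\Gamma(X_L,F)$.
\item Let $M$ be a complete perfect extension of $K^\flat$, with absolute Galois group $G$ and completed algebraic closure $M'$. Then the $H^b(\cC_{M'})$ are discrete $G$-modules, and there is a spectral sequence
\[H^a(G,H^b(\cC_{M'}))\Rightarrow H^{a+b}(\cC_M).\]
\end{enumerate}
\end{Lemma}
\begin{proof}
On perfectoid spaces over $K^\flat$, let $\cQ=\O/\m^\flat\O^+$, where $\m^\flat$ is the maximal ideal of $\Lambda$. We claim that
\begin{equation}\label{eq:kunneth}
R\Gamma(Y_{i,M},F\otimes\cQ)=A^i\otimes_\Lambda M/\m_M,
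\end{equation}
placed in degree $0$. Since $F$ is overconvergent, $F|_{Y_i}$ is the pullback of a sheaf on the profinite set $\Pi=\pi_0(Y_i)$. Such a sheaf is the same as a module over the ring $C(\Pi,\F_p)$ of continuous functions, and every such module is flat. By Lazard's theorem, $F|_{Y_i}$ is a filtered colimit of finite constant sheaves. We may therefore assume that $F=\F_p$.

On an affinoid perfectoid space $\Spa(R,R^+)$, the higher cohomology of $\O$ vanishes and that of $\O^+$ is almost zero \cite[Proposition~7.13]{Sch12}. Hence that of $\m^\flat\O^+=\m^\flat\otimes_\Lambda\O^+$ vanishes, and the cohomology of $\cQ$ is $R/\m^\flat R^+$ in degree $0$. For $Y_{i,M}$, the ring $R^+$ is almost isomorphic to $A^i\,\widehat\otimes_\Lambda\O_M$ by \cite[Proposition~6.18]{Sch12}. The quotient $R/\m^\flat R^+$ is insensitive to almost isomorphisms and to completion, so it equals $A^i\otimes_\Lambda M/\m_M$. This proves \eqref{eq:kunneth}.

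As $\phi-1$ is bijective on topologically nilpotent elements, we have an Artin--Schreier sequence
\[0\to F\to F\otimes\cQ\xrightarrow{\phi-1}F\otimes\cQ\to0.\]
By \eqref{eq:kunneth} and descent, $R\Gamma(X_L,F)$ is the fibre of $\phi-1$ on $A^\bullet\otimes_\Lambda L^\flat/\m_{L^\flat}$. Since $L^\flat$ is algebraically closed, $R\Gamma(X,F)=V^\bullet$ is the fibre of $\phi-1$ on $V^\bullet\otimes L^\flat/\m_{L^\flat}$. Part 1 follows.

For part 2, let $M_1/M$ be a finite Galois extension. Apply the Hochschild--Serre spectral sequence to the covers $Y_{i,M_1}\to Y_{i,M}$ and $\Spa M_1\to\Spa M$, and use \eqref{eq:kunneth} and its analogue for a point. This shows that each term of $E_{M_1}$ has no higher cohomology under the Galois group, and that its invariants form the corresponding term of $E_M$. We have $M'/\m_{M'}=\varinjlim M_1/\m_{M_1}$. So $\cC_{M'}$ is a bounded below complex of acyclic discrete $G$-modules with invariants $\cC_M$. This gives the spectral sequence.
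\end{proof}

\subsection{Proof of Theorem~\ref{t:criterion}}
We need one lemma from semilinear algebra.

\begin{Lemma}\label{l:semilinear}
Let $\kappa$ be an algebraic closure of $k(T)$. Let $W$ be a $k$-vector space with a bijective Frobenius-semilinear map $\phi$ such that $W^{\phi=1}=0$. Then $\phi-1$ is injective on $W\otimes_k\kappa$, and $w\mapsto w\otimes T$ embeds $W$ into its cokernel.
\end{Lemma}
\begin{proof}
Suppose that $\phi(x)=x$, and let $U\subseteq W$ be the smallest subspace with $x\in U\otimes_k\kappa$. Then $U$ is finite-dimensional and $\phi(U)=U$. As $k$ is algebraically closed, $U$ is spanned by fixed vectors \cite[Proposition~4.1.1]{Kat73}. Hence $U=0$ and $x=0$.

Now suppose that $(\phi-1)x=w\otimes T$. By injectivity, $x$ is fixed by all automorphisms of $\kappa$ over $k(T)$, so $x\in W\otimes_kk(T)^\perf$. Consider the $k$-linear projection
\[k(T)^\perf\to\textstyle\bigoplus_{i\in\Z}k\,T^{p^i}\]
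that takes the polynomial part of a rational function in some $T^{1/p^m}$ and then discards all other monomials. It commutes with $\phi$ and fixes $T$. We may therefore assume that $x=\sum_iw_i\otimes T^{p^i}$. If $x\neq0$, let $a$ and $b$ be the smallest and largest indices with $w_i\neq0$. Then $(\phi-1)x$ has non-zero coefficients at both $T^{p^a}$ and $T^{p^{b+1}}$, which is impossible. So $x=0$ and $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Conditions 1 and 2 are equivalent by Corollary~\ref{c:upgrade}. Condition 1 implies 3 by Lemma~\ref{l:defect}, the sequence \eqref{eq:ses} and Lemma~\ref{l:cone}.1. Clearly 3 implies 4.

It remains to show that 4 fails if 1 does. The space $\Spa\Omega$ is the limit of the affinoid \'etale neighbourhoods of the Gauss point of the unit disc, and each of these has a $K$-point. Hence $H^i(X,F)\to H^i(X_\Omega,F)$ is injective for all $i$. By Lemma~\ref{l:cone}.1, its cokernel is $H^i(\cC_{\Omega^\flat})$. We must show that this is infinite for some $i$.

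The field $\Omega^\flat$ is the completed algebraic closure of $K^\flat(T)$ for the Gauss norm. Choose a coefficient field $k\subseteq\Lambda$. Let $\kappa$ be the algebraic closure of $k(T)$ in $\Omega^\flat$, and let $M\subseteq\Omega^\flat$ be the closure of the $K^\flat$-span of $\kappa$. The field $\kappa$ embeds into the residue field of $\Omega^\flat$, so any $k$-basis of $\kappa$ is orthonormal over $K^\flat$. It follows that $M$ is a complete perfect field and that $\O_M$ is the $t$-adic completion of $\Lambda\otimes_k\kappa$. In particular,
\[W^i\otimes_\Lambda\O_M=W^i\otimes_k\kappa.\]
The completed algebraic closure of $M$ is $\Omega^\flat$. The residue field of $M$ is algebraically closed and its value group is divisible, so its absolute Galois group $G$ is a pro-$p$-group.

By Lemma~\ref{l:defect}, there is a smallest $n$ with $W^n\neq0$. Lemma~\ref{l:cone}.1 for $L=K$ shows that $\cC_{K^\flat}$ is acyclic, so $(W^n)^{\phi=1}=0$. From \eqref{eq:ses} and Lemma~\ref{l:semilinear}, we obtain
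\[H^i(\cC_M)=0\ \text{ for }i\leq n,\qquad W^n\hookrightarrow H^{n+1}(\cC_M).\]
Now apply Lemma~\ref{l:cone}.2. If $b$ is the lowest degree in which $\cC_{\Omega^\flat}$ has non-zero cohomology, then $\cC_M$ has no cohomology below degree $b$, and $H^b(\cC_M)=H^b(\cC_{\Omega^\flat})^G$. This group is non-zero, because a pro-$p$-group has non-zero invariants on every non-zero discrete $\F_p$-representation. Hence $b=n+1$, and $W^n$ embeds into $H^{n+1}(\cC_{\Omega^\flat})$. As $W^n$ is a non-zero $k$-vector space, it is infinite.
\end{proof}

\section{A Zariski-constructible counterexample}
We now prove Theorem~\ref{t:counter}, so $K$ has characteristic $p$. Let $q=p$ if $p\geq5$, and let $q=p^2$ otherwise. All that we use is that $q\geq4$. Let $x$ be the coordinate on $\A^1$, and consider the entire function
\[a(x)=\sum_{\substack{i\geq0\\ i\equiv-1\bmod(q-1)}}\varpi^{i^2}x^i.\]
The additive polynomial $P(u)=u+au^q+u^{q^2}$ is monic with derivative $1$. It therefore defines an exact sequence
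\begin{equation}\label{eq:L}
0\to\LL\to\O\xrightarrow{P}\O\to0
\end{equation}
on $\A^1_\et$, in which $\LL$ is a local system with stalks of order $q^2$. We put $F=j_!\LL$. We will write down classes in $H^2(\PP^1_\Omega,F)$, and detect them by pairing with approximate solutions of the equation adjoint to $P$.

\subsection{The adjoint equation}
For an entire function $w=\sum_{m\geq1}w_mx^m$ over $K$, define
\[C(w)=\sum_{m\geq1}w_{qm}^{1/q}x^m,\qquad P^\ast w=w+C(aw)+C^2(w).\]
Both are again entire. The function $a$ is chosen so that the $m$-th coefficient of $P^\ast w$ is controlled by $w_{m+1}$. This leaves $w_1$ free. Put $e=q^2+q-1$.

\begin{Lemma}\label{l:adjoint}
For every $c\in\O_K$ and $N\geq1$, there is a polynomial $w\in xK[x]$ with $w_1=\varpi^ec$ such that
\[(P^\ast w)_m=0\ \text{ for }m\leq N,\qquad |(P^\ast w)_m|\leq|\varpi|^{m^2}\ \text{ for all }m.\]
\end{Lemma}
\begin{proof}
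We look for $w$ in the form
\[w_m=\varpi^{(q-1)m^2+q^2}\zeta_m^{q^2},\qquad\zeta_m\in\O_K,\]
with $\zeta_1=c^{1/q^2}$ and $\zeta_m=0$ for $m>N+1$. The identity
\[(qm-n)^2+(q-1)n^2=q(q-1)m^2+q(n-m)^2\]
shows that
\[C(aw)_m=\varpi^{(q-1)m^2+q}\sum_n\varpi^{(n-m)^2}\zeta_n^q,\]
where $n$ runs through the integers with $1\leq n\leq qm$ and $n\equiv m+1\bmod(q-1)$. The index $n=m+1$ occurs. Every other index satisfies $|n-m|\geq2$, since $q\geq4$. Moreover, $C^2(w)_m=\varpi^{(q-1)q^2m^2+1}\zeta_{q^2m}$. Adding up, we find $(P^\ast w)_m=\varpi^{(q-1)m^2+q+1}f_m(\zeta)$, where
\[f_m=\zeta_{m+1}^q+\varpi^{q^2-q-1}\zeta_m^{q^2}+\sum_{n\neq m+1}\varpi^{(n-m)^2-1}\zeta_n^q+\varpi^{(q-1)(q^2-1)m^2-q}\zeta_{q^2m}.\]
All exponents of $\varpi$ in $f_m$ are positive. So $f_m$ has coefficients in $\O_K$ and is congruent to $\zeta_{m+1}^q$ modulo $\varpi$. The required bound thus holds for every choice of the $\zeta_m$.

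It remains to solve $f_1=\dots=f_N=0$ in $\zeta_2,\dots,\zeta_{N+1}$. The map
\[\O_K\langle s_1,\dots,s_N\rangle\to\O_K\langle\zeta_2,\dots,\zeta_{N+1}\rangle,\qquad s_m\mapsto f_m,\]
is finite free of rank $q^N$ modulo $\varpi$. As both rings are complete and $\varpi$-torsion-free, it is itself finite free of rank $q^N$. Its fibre over $s=0$ is thus a non-zero finite free $\O_K$-algebra. This has an $\O_K$-point because $K$ is algebraically closed.
\end{proof}

\subsection{Proof of Theorem~\ref{t:counter}}
Let $M$ be any complete extension of $K$. Let $\cR_M$ be the ring of Laurent series over $M$ that converge on $r\leq|x|<\infty$ for some $r$. If $i$ denotes the inclusion of $\infty$ into $\PP^1_M$, then $\cR_M=H^0(i^{-1}j_\ast\O)$. We have $H^1(\A^1_M,\O)=0$, since $\A^1_M$ is quasi-Stein. The triangle $j_!\O\to Rj_\ast\O\to i_\ast i^{-1}Rj_\ast\O$ therefore gives
\[H^1(\PP^1_M,j_!\O)=\cR_M/\O(\A^1_M),\]
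compatibly with $P$. Applying $j_!$ to \eqref{eq:L}, we obtain an injection
\[\delta_M:\cR_M/\bigl(P\cR_M+\O(\A^1_M)\bigr)\hookrightarrow H^2(\PP^1_M,F)\]
that is natural in $M$. Write $\wp M=\{b^p-b\mid b\in M\}$. This group contains $\m_M$, as well as $b^q-b$ for all $b\in M$.

\begin{Lemma}\label{l:obstruction}
If $\gamma\in M$ satisfies $\delta_M(\gamma/x)=0$, then $\gamma\varpi^e\O_K\subseteq\wp M$.
\end{Lemma}
\begin{proof}
Choose $u=\sum_{m\in\Z}u_mx^{-m}\in\cR_M$ such that $Pu-\gamma/x$ is entire. There is $r>0$ with $|u_m|\leq r^m$ for all $m\geq1$. For $v\in\cR_M$ and an entire function $w$ over $K$ with $w(0)=0$, let $\langle v,w\rangle$ be the constant term of $vw$. This vanishes when $v$ is entire, and it satisfies $\langle v^q,w\rangle=\langle v,C(w)\rangle^q$. Hence
\[\gamma w_1=\langle Pu,w\rangle=\langle u,w\rangle+\langle u,C(aw)\rangle^q+\langle u,C^2(w)\rangle^{q^2}\equiv\langle u,P^\ast w\rangle\pmod{\wp M}.\]
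Given $c\in\O_K$, take $w$ as in Lemma~\ref{l:adjoint}. Then
\[|\langle u,P^\ast w\rangle|\leq\sup_{m>N}r^m|\varpi|^{m^2},\]
which is less than $1$ for large $N$. Thus $\gamma\varpi^ec\in\wp M$.
\end{proof}

Let $M_0\subseteq\Omega$ be the completion of $K(T)$, and put $\gamma=\varpi^{-e-1}T$. We claim that
\begin{equation}\label{eq:nonzero}
\delta_\Omega(\lambda\gamma/x)\neq0\qquad\text{for all }\lambda\in\O_K^\times.
\end{equation}
Indeed, $H^2(\PP^1_\Omega,F)$ is the colimit of the groups $H^2(\PP^1_M,F)$ over the finite separable extensions $M$ of $M_0$. If \eqref{eq:nonzero} fails, then Lemma~\ref{l:obstruction} gives such an $M$ with
\[\varpi^{-1}T\O_K\subseteq\wp M.\]
By Artin--Schreier theory, the kernel of $M_0/\wp M_0\to M/\wp M$ is finite. Since $k$ is infinite, it follows that $b^p-b=cT/\varpi$ for some $c\in\O_K^\times$ and $b\in M_0$. Then $\beta=\varpi^{1/p}b$ has absolute value $1$ and satisfies $\beta^p\equiv cT$ modulo $\m_{M_0}$. So $T$ is a $p$-th power in the residue field $k(T)$ of $M_0$, which is absurd. This proves \eqref{eq:nonzero}.

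As $\delta_\Omega$ is additive, \eqref{eq:nonzero} shows that elements $\lambda\in\O_K$ with distinct residue classes give distinct classes $\delta_\Omega(\lambda\gamma/x)$. Hence $H^2(\PP^1_\Omega,F)$ is infinite. Next, choose $\lambda$ such that $\lambda$ and $\lambda-1$ are units, and extend $T\mapsto\lambda T$ to an isometric $K$-automorphism $\sigma$ of $\Omega$. Then
\[\sigma\delta_\Omega(\gamma/x)-\delta_\Omega(\gamma/x)=\delta_\Omega((\lambda-1)\gamma/x)\neq0.\]
Classes coming from $H^2(\PP^1,F)$ are fixed by $\sigma$, so $\delta_\Omega(\gamma/x)$ is not among them. This proves part 1. Part 2 follows from it by Theorem~\ref{t:criterion}. \qed

\section{The relative version and Proper Base Change}
As in \cite[\S5]{Sch13a} and \cite[\S4]{Heu24}, we pass to families by computing stalks. This step involves no almost mathematics. It is the reason for allowing general $K^+$ in Theorem~\ref{t:main}.

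\begin{proof}[Proof of Theorem~\ref{t:relative}]
For a geometric point $s:\Spa(C,C^+)\to S$, the fibre $X_s$ is a proper rigid space over $(C,C^+)$. In case 2, we have $(R^nf_{\et\ast}G)_s=H^n(X_s,G)$ for every sheaf $G$ by \cite[Proposition~2.6.1]{Hub96}. Moreover, $\O^+_X/\varpi$ restricts to $\O^+_{X_s}/\varpi$, as one sees on geometric points. So the stalk at $s$ of the map in question is \eqref{eq:pc} for $X_s$, and Theorem~\ref{t:main} applies.

In case 1, let $S'\to S$ be a morphism from an affinoid perfectoid space. For $G=F$ and for $G=F\otimes\O^+/\varpi$, let $\mathcal H(G)$ be the sheaf on $S'_\et$ associated to $U\mapsto H^n_v(X\times_SU,G)$. By \cite[Lemma~4.10]{Heu24}, its stalk at a geometric point $s$ of $S'$ is $H^n_\et(X_s,G)$. Theorem~\ref{t:main} thus shows that
\[\mathcal H(F)\otimes\O^+/\varpi\to\mathcal H(F\otimes\O^+/\varpi)\]
is an isomorphism. As this holds for all $S'$, the result follows by v-sheafification.
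\end{proof}

In the locally Noetherian setting, we also obtain an extension of \cite[Theorem~1.4]{Heu24} to quasi-unipotent $\F_p$-sheaves. By Theorem~\ref{t:counter}, quasi-unipotence cannot be dropped from it.

\begin{Corollary}
Let $f:X\to S$ and $F$ be as in Theorem~\ref{t:relative}.2. Let $g:S'\to S$ be a morphism of locally Noetherian analytic adic spaces, and let $f':X'\to S'$ and $g':X'\to X$ be the base changes. Then
\[g^{-1}R^nf_{\et\ast}F\to R^nf'_{\et\ast}g'^{-1}F\]
is an isomorphism for all $n$.
\end{Corollary}
\begin{proof}
Let $s'$ be a geometric point of $S'$ lying over the geometric point $s$ of $S$. The stalk of the map at $s'$ is $H^n(X_s,F)\to H^n(X'_{s'},F)$. By Lemma~\ref{l:rank-one}, we may replace $s$ and $s'$ by their generalisations of rank one. The map is then an isomorphism by Theorems~\ref{t:main} and~\ref{t:criterion}.
\end{proof}

\end{document}
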